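# Counting contingency tables within a polynomial factor and integer flows within a simply exponential factor

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a concave maximization problem whose value estimates the number of $m\times n$ non-negative integer matrices with prescribed row and column sums within a factor of $N^{O(1)}$, where $N$ is the sum of the entries. The row and column sums are arbitrary. Barvinok's estimate and its later refinements lose a factor of $N^{O(m+n)}$. For weighted tables and integer flows, we show that a determinantal correction reduces the loss to $e^{O(m+n)}$, independently of $N$. The second result extends to all totally unimodular systems.

## 1. Introduction and main results

Fix $m,n\ge2$ and positive integer vectors $R=(r_1,\dots,r_m)$ and $C=(c_1,\dots,c_n)$ with the same sum $N$. Let $\mathcal P=\mathcal P(R,C)$ be the polytope of non-negative matrices with row sums $R$ and column sums $C$. Its integer points are the *contingency tables* with *margins* $R,C$, and $\#(R,C)$ denotes their number. Put
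$$g(x)=(x+1)\ln(x+1)-x\ln x,\qquad v(x)=x(1+x),\qquad q(x)=\frac{x}{1+x}.$$
These are the entropy, the variance and the ratio of the geometric distribution with mean $x$. For a vector or a matrix, $g$ denotes the sum over the entries.

Barvinok [Ba09] proved that $\rho=\exp\max_{\mathcal P}g$ satisfies
$$\rho\ \ge\ \#(R,C)\ \ge\ N^{-O(m+n)}\rho .$$
Brändén, Leake and Pak [BLP23] improved the factor on the right to $e^{1-m-n}\prod_{i\ge2}(r_i+1)^{-1}\prod_j(c_j+1)^{-1}$, and Shapiro [Sh10] improved the upper bound. For $m=n$ and all margins equal to $n$, these bounds are still a factor of $n^{\Omega(n)}$ apart. Asymptotic formulas are known for sparse margins [GM08], for a range of constant margins [CM10], and for tame margins [BH12]. A randomized approximation scheme for all margins was recently announced in [OAI26], see also [CL26]. We are concerned with explicit deterministic estimates.

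For a non-negative vector $\mathbf x$ with integer sum $r$, let $\eta(\mathbf x)$ be the largest entropy of a random non-negative integer vector whose coordinates sum to $r$ and whose expectation is $\mathbf x$. By duality,
$$\eta(\mathbf x)=\inf_{\mathbf y>0}\Big(\ln h_r(\mathbf y)-\sum_j x_j\ln y_j\Big),$$
where $h_r$ is the complete homogeneous symmetric polynomial of degree $r$.

**(1.1) Theorem.** *For a matrix $X\in\mathcal P$ with rows $X_{i\bullet}$ and columns $X_{\bullet j}$, define*
$$B(X)=\sum_{i=1}^m\eta(X_{i\bullet})+\sum_{j=1}^n\eta(X_{\bullet j})-g(X).$$
*Then $B$ is concave on $\mathcal P$, and $\kappa=\exp\max_{\mathcal P}B$ satisfies*
$$\kappa\ \le\ \#(R,C)\ \le\ N^{\gamma}\kappa,$$
*where $\gamma$ is an absolute constant.*

The upper bound is optimal up to the value of $\gamma$, which must be at least $1$ (Section 2.2). We do not determine the best $\gamma$.

The function $B$ is a Bethe approximation to the entropy. For permanents, concavity of the Bethe approximation is due to Vontobel [Vo13] and the lower bound to Gurvits [Gu11]; see [AO17], [SV19] for extensions.

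Next, let $W=(w_{ij})$ be a non-negative matrix and let $T(R,C;W)$ be the sum of $\prod w_{ij}^{d_{ij}}$ over all tables $(d_{ij})$. For 0-1 weights this counts integer flows in a bipartite network.

**(1.2) Theorem.** *Suppose that $T(R,C;W)>0$. Let $Z=(z_{ij})$ be the unique maximum point of $g(X)+\sum x_{ij}\ln w_{ij}$ on $\mathcal P$, where $0\ln 0=0$, and let $\ln\rho$ be the maximum value. Let $Q$ be the $(m+n)\times(m+n)$ matrix of the quadratic form $\sum_{ij}v(z_{ij})(s_i+t_j)^2$. Then*
$$6^{-(m+n)}\frac{\rho}{\sqrt{\det(I+Q)}}\ \le\ T(R,C;W)\ \le\ 2^{m+n}\frac{\rho}{\sqrt{\det(I+Q)}}.$$

Thus the error in Theorem 1.3 of [Ba09] is determined, for every instance, up to a factor of $e^{O(m+n)}$. We deduce this from a general statement.

**(1.3) Theorem.** *Let $A$ be a totally unimodular $d\times n$ matrix, and let $\xi$ be a vector of $n$ independent log-concave integer random variables. Suppose that $b=\mathbf E A\xi$ is an integer vector, and let $Q$ be the covariance matrix of $A\xi$. Then*
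$$6^{-d}\ \le\ \Pr(A\xi=b)\sqrt{\det(I+Q)}\ \le\ 2^d .$$

More precisely, we prove $\Pr(A\xi=b)\ge\det\big(2\pi e(2Q+I/9)\big)^{-1/2}$. Truncated geometric variables are allowed, so the theorem also covers bounded entries.

The closest earlier bounds are those of Leake and Mohammadi Yekta [LM26a], [LM26b], who count integer points in totally unimodular polytopes within a factor of $e^d(1+\|b\|_1)^d$. The determinant comes from the Gaussian approximation of Barvinok and Hartigan [BH10], and Theorem 1.3 is a discrete counterpart of the volume estimate of Barvinok and Rudelson [BR24].

Section 2 contains a consequence of Theorem 1.1 and two examples. In Section 3 we state the two gluing theorems from which Theorem 1.1 follows. Section 4 collects inequalities for flows. The gluing theorems are proved in Sections 5 and 6, and the main results in Section 7.

The symbols $\lesssim$, $\asymp$ and $O(\cdot)$ involve absolute constants only, and $\mathbf H$ denotes entropy.

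## 2. The independence heuristic and two examples

**(2.1) Constant margins.** Good [Goo76] proposed the estimate
$$I(R,C)=\binom{N+mn-1}{N}^{-1}\prod_i\binom{r_i+n-1}{r_i}\prod_j\binom{c_j+m-1}{c_j}.$$
It can be too small by a factor exponential in $mn$ [Ba09]. Theorem 1.1 repairs it by replacing its three factors with maximum entropies at a common mean $X$.

If $R$ and $C$ are constant vectors, then by symmetry and concavity $B$ is largest at the constant matrix. In this case $\kappa/I(R,C)$ is the probability that $mn$ independent geometric variables with mean $N/mn$ have sum $N$. By Section 4.1 this probability is $\gtrsim1/N$. Hence, for constant margins, Good's estimate is correct within $N^{O(1)}$ for all shapes and densities.

**(2.2) The polynomial loss is necessary.** For $R=C=(r,r)$ we have $\#(R,C)=r+1$, whereas $\kappa=(r+1)^4e^{-4g(r/2)}\to16/e^4$. Hence $\gamma\ge1$. Placing many copies of this example along the diagonal of $W$ shows that the upper bound of Theorem 1.1 does not extend to arbitrary weights.

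**(2.3) Failure of log-concavity.** The lower bound in Theorem 1.3 would follow from Jensen's inequality if $b\mapsto\ln\Pr(A\xi=b)$ extended to a concave function on $\mathbb R^d$. Question 1.6 of [LM26b] asks whether the logarithm of the number of non-negative integer solutions of a unimodular system satisfies Jensen's inequality. It does not.

Take variables $u_1,u_2,u_3$ and $k$ arrays $x^1,\dots,x^k$ of size $2\times3$, subject to
$$u_1+u_2+u_3=b_1,\qquad \sum_jx^l_{1j}=b_2,\qquad \sum_jx^l_{2j}=b_3,\qquad u_j+x^l_{1j}+x^l_{2j}=1\quad(j=1,2)$$
for all $l$.

We check total unimodularity by the Ghouila-Houri criterion [Sc86, Theorem 19.3]: every set of columns must admit signs that make all row sums $0$ or $\pm1$. For each $l$, the four forms involving $x^l$, together with $u_1+u_2$, give a submatrix of a bipartite incidence matrix, so they admit such signs. If $u_1,u_2$ both belong to the set, they receive opposite signs. After reversing all signs for some values of $l$, the $k$ choices therefore agree. Finally, choose the sign of $u_3$ to suit the first equation.

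For $(b_1,b_2,b_3)=(0,2,1)$, $(0,1,2)$ and $(3,0,0)$, the numbers of solutions are $3^k$, $3^k$ and $1$. At the average $(1,1,1)$ the number is $3\cdot2^k$, and $(3\cdot2^k)^3<9^k$ for $k\ge28$. This example does not settle Barvinok's original question for tables [Ba07].

## 3. Gluing rows to columns

Let $F$ be a set of cells of an $m\times n$ matrix. We call these cells *glued* and the others *free*. Let $\Omega_F$ be the finite set of pairs $(t,t')$ of non-negative integer matrices such that $t$ has row sums $R$, $t'$ has column sums $C$, and $t_p=t'_p$ for $p\in F$.

For a positive matrix $X\in\mathcal P$, let $H_F(X)$ be the largest entropy of a distribution on $\Omega_F$ with $\mathbf Et=\mathbf Et'=X$, and put
$$B_F(X)=H_F(X)-\sum_{p\notin F}g(x_p).$$
Then $B_\emptyset=B$. If all cells are glued, then $B_F(X)\le\ln\#(R,C)$.

By the integrality of flow polytopes, $(X,X)$ lies in the relative interior of the convex hull of $\Omega_F$. Entropy duality therefore gives
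$$H_F(X)=\min_{\alpha,\beta>0}\Big(\ln\sum_{(t,t')\in\Omega_F}\prod_p\alpha_p^{t_p}\beta_p^{t'_p}-\sum_px_p\ln(\alpha_p\beta_p)\Big).\tag{3.0.1}$$
A distribution proportional to $\prod\alpha_p^{t_p}\beta_p^{t'_p}$ is called a *Gibbs measure*. The minimizing weights give the Gibbs measure with $\mathbf Et=\mathbf Et'=X$.

Gluing a cell never decreases $B_F$.

**(3.1) Theorem.** *For every positive $X\in\mathcal P$, every $F$ and every cell $p\notin F$, we have $B_{F\cup\{p\}}(X)\ge B_F(X)$.*

Gluing most of a column increases $B_F$ very little, provided that many larger columns are still free.

**(3.2) Theorem.** *There is an absolute constant $K$ with the following property. Let $m>5$, and let $X\in\mathcal P$ be a positive matrix whose entries are non-increasing along every row and column. Put $F_j=\{(i,j'):\ i>5,\ j'\ge j\}$. Then*
$$B_{F_j}(X)-B_{F_{j+1}}(X)\ \lesssim\ \frac1j\qquad\text{for } K<j\le n.$$

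## 4. Preliminaries on log-concavity and flows

**(4.1) Log-concave sequences.** A non-negative sequence $f$ on $\mathbb Z$ is *log-concave* if its support is an interval and $f(s)^2\ge f(s-1)f(s+1)$. Products and convolutions preserve this property. Suppose that $S$ has a log-concave probability function $f$, variance $\sigma^2$ and mode $u_0$. By Theorem 1.1 and Propositions 3.1 and 6.2 of [BMM20],
$$\max f\le\frac1\sigma,\qquad \mathbf E|S-u_0|\le\frac{\sqrt6}{\max f},\qquad \mathbf H(S)\le\frac12\ln\Big(2\pi e\big(\sigma^2+\tfrac1{12}\big)\Big),$$
and $\max f\le(2\sigma^2)^{-1/2}$ if $f$ is symmetric. If $\mathbf ES$ is an integer, Jensen's inequality gives $f(\mathbf ES)\ge e^{-\mathbf H(S)}\gtrsim1/(1+\sigma)$.

Let $A$ be an integer matrix. For each column $j$, let $w_j$ be a log-concave sequence that is summable or vanishes on the negative integers. For integer vectors $b,\sigma,\delta$, define
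$$T(b)=\sum_{Ax=b}\prod_jw_j(x_j),\qquad N_\sigma(\delta)=\sum_{A(2x-\sigma)=\delta}\prod_jw_j(x_j)w_j(\sigma_j-x_j),$$
with sums over integer vectors $x$. Then
$$T(b_1)T(b_2)=\sum_{A\sigma=b_1+b_2}N_\sigma(b_1-b_2).\tag{4.1.1}$$

**(4.2) Lemma.**

1. *If $A$ is totally unimodular, then $N_\sigma(2u)\le N_\sigma(0)$ for every integer vector $u$.*
2. *Let $A$ be the incidence matrix of a directed graph, so that $Ax$ is the vector of net outflows. Let $a=\mathbf e_k-\mathbf e_o$ and $a'=\mathbf e_l-\mathbf e_o$, where $k,l\neq o$ are vertices and $k=l$ is allowed. Then, for all integer vectors $y$ and integers $s,s'\ge0$,*
$$T(y)\,T(y+sa+s'a')\le T(y+sa)\,T(y+s'a').$$

Part (1) is essentially in [LM26b]. The induction below comes from that paper and goes back to [CI20].

*Proof.* The sequence $x\mapsto w_j(x)w_j(\sigma_j-x)$ is a non-negative combination of indicators of finite intervals centered at $\sigma_j/2$. For a box $\mathcal B$ of integer points with center $\sigma/2$, let $n_{\mathcal B}(\delta)$ count the points $x\in\mathcal B$ with $A(2x-\sigma)=\delta$. To prove $N_\sigma(\delta)\le N_\sigma(\delta')$, it suffices to prove $n_{\mathcal B}(\delta)\le n_{\mathcal B}(\delta')$ for all boxes.

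We claim that this holds as soon as $n_{\mathcal B}(\delta)>0$ implies $n_{\mathcal B}(\delta')>0$ for all boxes. Indeed, $n_{\mathcal B}(\delta)=n_{\mathcal B}(-\delta)$, and sorting pairs of points by their sum $\sigma'$ gives
$$n_{\mathcal B}(\delta)^2=\sum_{A\sigma'=A\sigma}n_{\mathcal B\cap(\sigma'-\mathcal B)}(\delta).$$
The term $\sigma'=\sigma$ equals $n_{\mathcal B}(\delta)$, and all other terms involve smaller boxes. By induction on the size of the box,
$$n_{\mathcal B}(\delta)^2-n_{\mathcal B}(\delta)\le n_{\mathcal B}(\delta')^2-n_{\mathcal B}(\delta'),$$
and the claim follows.

For (1), if $n_{\mathcal B}(2u)>0$, then $A\sigma/2$ is an integer vector. The polytope $\{x\in\operatorname{conv}\mathcal B:Ax=A\sigma/2\}$ contains $\sigma/2$, so by total unimodularity it contains an integer point.

For (2), let $x\in\mathcal B$ satisfy $A(2x-\sigma)=sa+s'a'$. Decompose the integer flow $2x-\sigma$ into unit paths and cycles that agree with it in sign. Let $P$ be the sum of $s'$ of the paths from $k$ to $o$. Then $|2x-\sigma-2P|\le|2x-\sigma|$ in each coordinate, so $x-P\in\mathcal B$ and $n_{\mathcal B}(sa-s'a')>0$. Now apply (4.1.1). ∎

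**(4.3) The network of a Gibbs measure.** Take a vertex for each row, a vertex for each column, and one more vertex $o$. A glued cell $p=(i,j)$ gives an arc from row $i$ to column $j$, of weight $\alpha_p\beta_p$. A free cell gives an arc from row $i$ to $o$, of weight $\alpha_p$, and an arc from $o$ to column $j$, of weight $\beta_p$. To an arc of weight $w$ we attach the sequence $w^s$, $s\ge0$.

Let $b$ equal $r_i$ at row $i$, $-c_j$ at column $j$, and $0$ at $o$. Then $\Omega_F$ is the set of flows with net outflow $b$. Put $a_i=\mathbf e_{\text{row }i}-\mathbf e_o$ and $a'_j=\mathbf e_{\text{column }j}-\mathbf e_o$. Removing $s$ units of flow from an arc shows that, for a free cell $p=(i,j)$,
$$\Pr(t_p\ge s)=\alpha_p^s\frac{T(b-sa_i)}{T(b)},\qquad \Pr(t'_p\ge s)=\beta_p^s\frac{T(b+sa'_j)}{T(b)}.\tag{4.3.1}$$
Joint tails of two different variables are expressed in the same way. In particular, the free cells of a row are ordered by $\alpha_p$ exactly as they are by $\mathbf Et_p$.

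**(4.4) Lemma.** *Fix a Gibbs measure and put $D_p=v(\mathbf Et_p)-\operatorname{Var}t_p$. There are numbers $\Gamma_{ii'}(s,s')\ge0$ such that, for free cells $p\ne p'$ in rows $i,i'$,*
$$-\operatorname{Cov}(t_p,t_{p'})=\sum_{s,s'\ge1}\alpha_p^s\alpha_{p'}^{s'}\Gamma_{ii'}(s,s'),\qquad \frac{D_p}2=\sum_{s,s'\ge1}\alpha_p^{s+s'}\Gamma_{ii}(s,s').$$
*Moreover,*
$$\sum_{p'\ne p\text{ free}}|\operatorname{Cov}(t_p,t_{p'})|\le\operatorname{Var}t_p\le v(\mathbf Et_p).$$

*Proof.* Put
$$\Gamma_{ii'}(s,s')=\frac{T(b-sa_i)T(b-s'a_{i'})}{T(b)^2}-\frac{T(b-sa_i-s'a_{i'})}{T(b)}.$$
This is non-negative by Lemma 4.2(2). The first identity follows from (4.3.1). So does the second, because
$$\frac{D_p}2=\sum_{s,s'\ge1}\big(\Pr(t_p\ge s)\Pr(t_p\ge s')-\Pr(t_p\ge s+s')\big).\tag{4.4.1}$$
Lemma 4.2(2) with $y=b-sa_i$ similarly gives $\operatorname{Cov}(t_p,t'_{p'})\ge0$ for all free $p'$. The sum of $t_{p'}-t'_{p'}$ over the free cells is identically zero. Taking its covariance with $t_p$ proves the last assertion. ∎

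## 5. Proof of Theorem 3.1

Let $p=(i,j)$ and $q=q(x_p)$, and let $\alpha,\beta$ attain the minimum in (3.0.1) for $F\cup\{p\}$. Let $M(u,u')$ be the total weight of the pairs in $\Omega_F$ with $t_p=u$ and $t'_p=u'$. For $\lambda,\lambda'>0$ with $\lambda\lambda'=q$, put
$$Z(u,u')=\sum_{k,k'\ge0}M(u+k,u'+k')\lambda^k\lambda'^{\,k'}.$$
In (3.0.1) for $F$, use the same weights with $\alpha_p,\beta_p$ multiplied by $\lambda,\lambda'$. Since $g(x_p)=-\ln(1-q)-x_p\ln q$, it suffices to choose $\lambda$ so that
$$\Delta=\sum_{s\ge0}M(s,s)-(1-q)Z(0,0)\ \ge\ 0.$$

We have $M(s,s)=Z(s,s)-\lambda Z(s+1,s)-\lambda'Z(s,s+1)+qZ(s+1,s+1)$. Summing over $s$ gives
$$\Delta=\sum_{s\ge0}\big(Z(s+1,s+1)+qZ(s,s)-\lambda Z(s+1,s)-\lambda'Z(s,s+1)\big).$$
The indices with $Z(s,s)>0$ form an initial interval, and the other terms vanish. On this interval put
$$\varrho_s=\frac{Z(s+1,s)}{Z(s,s)},\qquad \varrho'_s=\frac{Z(s,s+1)}{Z(s,s)}.$$

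In the network with the modified weights, $Z(u,u')=\alpha_p^u\beta_p^{u'}T(b-ua_i+u'a'_j)$. Apply Lemma 4.2(2) to the three vertices $o$, row $i$ and column $j$, letting each in turn be the common vertex. We obtain, respectively, that $Z(s+1,s+1)\ge Z(s,s)\varrho_s\varrho'_s$, that $\varrho_s$ is non-increasing, and that $\varrho'_s$ is non-increasing.

Let $\bar\varrho,\bar\varrho'$ be the averages with weights $Z(s,s)$. By Chebyshev's sum inequality,
$$\Delta\ \ge\ \sum_sZ(s,s)(\varrho_s-\lambda')(\varrho'_s-\lambda)\ \ge\ \frac{(\lambda\bar\varrho-q)(\lambda'\bar\varrho'-q)}{q}\sum_sZ(s,s).$$
It remains to arrange that $\lambda\bar\varrho=\lambda'\bar\varrho'$. From the definition of $Z$,
$$\sum_s\big(\lambda Z(s+1,s)-\lambda'Z(s,s+1)\big)=\sum_{u>u'}M(u,u')\lambda^{u-u'}-\sum_{u<u'}M(u,u')(q/\lambda)^{u'-u}.$$
Some distribution with full support on $\Omega_F$ has $\mathbf E(t_p-t'_p)=0$, so the two sums on the right are both zero or both non-zero. In the first case any $\lambda$ works. In the second case the intermediate value theorem supplies $\lambda$. ∎

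## 6. The sum of a free column and the proof of Theorem 3.2

We first describe the distribution that attains $\eta(\mathbf x)$.

**(6.1) Lemma.** *Let $\mathbf x$ be a positive vector with integer sum $c$, and let $\sigma^2=\sum v(x_i)$. There are numbers $0\le\delta_i\lesssim1/\sigma$ with the following property. Define $y_i$ by $q(y_i)=e^{-\delta_i}q(x_i)$, and let $\xi_i$ be independent geometric variables with means $y_i$. Then $\eta(\mathbf x)$ is attained by the law of $\xi$ conditioned on $\sum\xi_i=c$, and*
$$y_i\asymp x_i,\qquad \Pr\Big(\sum\xi_i=c\Big)\gtrsim\frac1\sigma,\qquad \eta(\mathbf x)\ge g(\mathbf x)-\ln\sigma-O(1).$$

*Proof.* The optimal distribution is proportional to $\prod w_i^{t_i}$. Rescale the $w_i$ by a common factor so that $w_i=q(x_i^*)$ with $\sum x_i^*=c$. Let $S$ be a sum of independent geometric variables with means $x_i^*$. Denote its probability function by $f$ and its variance by $\sigma_*^2\ge c\ge1$. By Section 4.1, $f(c)\asymp\max f\asymp1/\sigma_*$. With $H_s=f(c-s)/f(c)$, we have
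$$x_i=\sum_{s\ge1}w_i^sH_s,\qquad x_i^*=\sum_{s\ge1}w_i^s,\qquad H_s\lesssim1.\tag{6.1.1}$$
Also $H_1\ge1$, since otherwise log-concavity would give $H_s<1$ for all $s\geq 1$, and so $\sum x_i<c$.

Let $s_0=\max(1,\lfloor\epsilon\sigma_*\rfloor)$, where $\epsilon$ is a small absolute constant. We claim that
$$H_s\ge\tfrac12\quad(1\le s\le s_0),\qquad |H_s-1|\lesssim s/\sigma_*\quad(s\ge1).\tag{6.1.2}$$
If $\epsilon\sigma_*<1$, this is already proved. Otherwise, suppose that $f(c\pm s_0)<f(c)/2$ for one of the signs. For that sign, $f(c\pm s)\le2^{1-s/s_0}\max f$ for all $s\ge0$. Hence
$$\mathbf E|S-c|=2\,\mathbf E\big(\pm(S-c)\big)_+\lesssim\epsilon^2\sigma_*.$$
On the other hand, $\max f\le1/\sigma_*$ and $\sigma_*\ge4$ imply $\mathbf E|S-c|\ge\sigma_*/16$. For small $\epsilon$ this is a contradiction. Thus $f(c\pm s_0)\ge f(c)/2$ for both signs, and log-concavity gives $|\ln H_s|\le(s/s_0)\ln2$ for $s\le s_0$. This proves (6.1.2).

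Since $1+x_i^*\lesssim s_0$, relations (6.1.1) and (6.1.2) give $x_i\asymp x_i^*$ and $|x_i-x_i^*|\lesssim v(x_i^*)/\sigma_*$. Therefore $\sigma\asymp\sigma_*$. As $(\ln q)'=1/v$, we also get $|\ln q(x_i)-\ln w_i|\lesssim1/\sigma$.

Choose $0\le\theta\lesssim1/\sigma$ so that $e^{-\theta}w_i\le q(x_i)$ for all $i$, and put $q(y_i)=e^{-\theta}w_i$. Then $0\le\delta_i\lesssim1/\sigma$ and
$$1\le x_i/y_i=1+(e^{\delta_i}-1)(1+x_i)\lesssim1.$$
Decreasing the ratio of a geometric variable decreases its variance, so $\ln\mathbf Ee^{-\theta(S-c)}\le\theta^2\sigma_*^2/2\lesssim1$. Hence $\Pr(\sum\xi_i=c)=f(c)/\mathbf Ee^{-\theta(S-c)}\gtrsim1/\sigma$. Finally,
$$\eta(\mathbf x)-\ln\Pr\Big(\sum\xi_i=c\Big)=\sum_i\big(-\ln(1-q(y_i))-x_i\ln q(y_i)\big)\ge g(\mathbf x).\qquad∎$$

Next we show that the sum of a free column of $t$ behaves like a sum of independent geometric variables. We use a differential equation for its generating function, in the manner of Tikhomirov [Ti80].

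**(6.2) Lemma.** *Consider a Gibbs measure, a non-empty set $L$ of rows, and a column $j=k+1$ with $k\ge8$. Suppose that for all $i\in L$ and $j'\le j$, the cell $(i,j')$ is free and $\alpha_{ij'}\ge\alpha_{ij}$. With all indices ranging over $L$, put*
$$t_i=t_{ij},\quad D_i=D_{ij},\quad \mu_i=\mathbf Et_i,\quad S=\sum t_i,\quad \omega^2=\sum v(\mu_i),\quad v_*=\max v(\mu_i),$$
$$\phi(z)=\mathbf Ez^S,\qquad \phi_1(z)=\prod\big(1+\mu_i(1-z)\big)^{-1}.$$
*For $|z|=1$, put $\zeta=1-z$, $\lambda=\omega|\zeta|$ and $M=1+v_*|\zeta|^2$. Then:*

1. $D_i+\sum_{i'\ne i}|\operatorname{Cov}(t_i,t_{i'})|\le2v(\mu_i)/k$;
2. $|\phi(z)|\lesssim\min(1,1/\lambda)$;
3. *if $M\le k/4$, then* $|\phi(z)-\phi_1(z)|\lesssim M^2k^{-1}\min(\lambda^2,\lambda^{-2})$.

*Proof.* Let $j'<j$. The identities of Lemma 4.4 give $|\operatorname{Cov}(t_i,t_{ij'})|\ge D_i/2$ and, for $i'\ne i$, $|\operatorname{Cov}(t_i,t_{i'j'})|\ge|\operatorname{Cov}(t_i,t_{i'})|$. Summing over $i'$ and the $k$ values of $j'$, and using the last assertion of that lemma, we obtain (1). In particular,
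$$(1-2/k)\,\omega^2\le\operatorname{Var}S\le\omega^2.$$

Redirect the arcs carrying $t_i$, $i\in L$, to a new vertex $o'$. Let $T'$ refer to the new network, and put $b_u=b-u(\mathbf e_{o'}-\mathbf e_o)$. Then $f(u)=\Pr(S=u)=T'(b_u)/T(b)$ is log-concave by Lemma 4.2(2). Summation by parts gives $|\zeta\phi(z)|\le2\max f\lesssim1/\omega$, which proves (2). We prove (3) in three steps.

*The differential equation.* For $u$ in the support of $f$, define
$$H_{is}(u)=\frac{T'(b_u-sa_i)}{T'(b_u)},\qquad \pi_s(u)=\sum_{i\in L}\alpha_{ij}^sH_{is}(u).$$
By Lemma 4.2(2), $H_{is}(u)$ is non-increasing in $u$. If $p$ is a free cell in any row $i$ and its arc was not redirected, then $\mathbf E(t_p\mid S=u)=\sum_s\alpha_p^sH_{is}(u)$ is therefore non-increasing. Similarly, $\mathbf E(t'_p\mid S=u)$ is non-decreasing for every free $p$.

The sum of the latter variables minus the sum of the former is $S$. Hence, when $u$ grows by one, the former expectations decrease by at most one in total. Keeping only the cells $(i,j')$ with $i\in L$ and $j'<j$, we get
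$$\pi_s(u)\ge\pi_s(u+1),\qquad \sum_{s\ge1}\big(\pi_s(u)-\pi_s(u+1)\big)\le\frac1k\tag{6.2.1}$$
whenever $u$ and $u+1$ lie in the support.

Removing $s$ units from a redirected arc gives $\Pr(t_i\ge s,\,S=u)=\alpha_{ij}^sT'(b_{u-s}-sa_i)/T(b)$. This vanishes if $f(u-s)=0$, because the $s$ units can be put into the cell $(i,1)$ of $t$. Summing over $i$ and $s$, we obtain $uf(u)=\sum_sf(u-s)\pi_s(u-s)$. Summing over $i$ and $u$, we obtain $\mathbf E\pi_s(S)=\sum_i\Pr(t_i\ge s)$. Therefore
$$\phi'=\Pi\phi+\mathcal E,$$
where
$$\Pi(w)=\sum_i\sum_{s\ge1}\Pr(t_i\ge s)w^{s-1},\qquad \mathcal E(w)=\sum_{s\ge1}w^{s-1}\operatorname{Cov}(\pi_s(S),w^S).$$
Likewise $\phi_1'=\Pi_1\phi_1$, where $\Pi_1(w)=\sum_i\mu_i/(1+\mu_i(1-w))$.

*The error terms.* Let $|w|\le1$. Fix $i$, and put $P_s=\Pr(t_i\ge s)$ and $P(w)=\sum_{s\ge1} P_sw^{s-1}$. Then
$$P(w)\big(1+\mu_i(1-w)\big)-\mu_i=(1-w)\sum_{s,s'\ge1}(P_sP_{s'}-P_{s+s'})w^{s-1}.$$
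The coefficients $P_sP_{s'}-P_{s+s'}$ are non-negative and sum to $D_i/2$, see (4.4.1). Since $|1+\mu_i(1-w)|\ge1$, part (1) yields
$$|\Pi(w)-\Pi_1(w)|\le|1-w|\,\omega^2/k.\tag{6.2.2}$$

By (6.2.1), $|\mathcal E(w)|\le k^{-1}\sum_u|\operatorname{Cov}(1_{S>u},w^S)|$. We bound this sum in two ways.

First, $w^S=1-(1-w)\sum_{u'\ge0}w^{u'}1_{S>u'}$, and the indicators are non-negatively correlated. So the sum is at most $|1-w|\operatorname{Var}S$.

Second, $|1-w|\,|\operatorname{Cov}(1_{S>u},w^S)|$ is at most the total variation of the sequence $u'\mapsto f(u')(1_{u'>u}-\Pr(S>u))$. Let $u_0$ be a mode of $f$. This variation is at most $2f(u+1)+2f(u_0)\Pr(S>u)$ for $u\ge u_0$, and at most $2f(u)+2f(u_0)\Pr(S\le u)$ for $u<u_0$. These bounds sum to at most $2+2f(u_0)\mathbf E|S-u_0|<7$. Thus
$$|\mathcal E(w)|\le\frac1k\min\Big(|1-w|\,\omega^2,\ \frac7{|1-w|}\Big).\tag{6.2.3}$$

*Integration along a chord.* Put $z_\tau=1-\tau\zeta$ for $0\le\tau\le1$, and $a=\lambda^2/(8M)$. Since $\operatorname{Re}\zeta=|\zeta|^2/2$,
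$$\operatorname{Re}\,\zeta\Pi_1(z_\tau)=\sum_i\frac{(\mu_i/2+\tau\mu_i^2)|\zeta|^2}{1+(\tau\mu_i+\tau^2\mu_i^2)|\zeta|^2}\ge4a\tau.$$
Hence $|\phi_1(z_\tau)|\le e^{-2a\tau^2}$. By (6.2.2) and $M\le k/4$, we also have $\operatorname{Re}\,\zeta\Pi(z_\tau)\ge2a\tau$.

The difference $\phi-\phi_1$ vanishes at $1$ and satisfies
$$(\phi-\phi_1)'=\Pi(\phi-\phi_1)+(\Pi-\Pi_1)\phi_1+\mathcal E.$$
Solving this equation along the chord and using (6.2.2) and (6.2.3), we get
$$|\phi(z)-\phi_1(z)|\le\frac1k\int_0^1e^{-a(1-\tau^2)}\Big(\lambda^2e^{-2a\tau^2}+\min(\lambda^2,7/\tau)\Big)d\tau.$$
Splitting at $\tau=1/2$ shows that the integral is
$$\lesssim\lambda^2e^{-3a/4}+\min(\lambda^2,1/a)\lesssim M^2\min(\lambda^2,\lambda^{-2}).\qquad∎$$

**(6.3) Proof of Theorem 3.2.** Put $k=j-1$, $L=\{6,\dots,m\}$, $c=c_j$ and $x_i=x_{ij}$. Let $\sigma,\delta_i,y_i,\xi_i$ be given by Lemma 6.1. Write $G_x$ and $G_y$ for the product geometric distributions on $\mathbb Z_+^L$ with means $x_i$ and $y_i$.

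Take the Gibbs measure attaining $H_{F_{j+1}}(X)$. Column $j$ of $t'$ is independent of $t$ and has the law described in Lemma 6.1. Let $t_L,t'_L$ be the restrictions of the two $j$-th columns to $L$. In (3.0.1) for $F_j$, use the same weights with $\alpha_{ij}$ divided by $q(x_i)$ for $i\in L$. This gives
$$B_{F_j}(X)-B_{F_{j+1}}(X)\le\ln\sum_{\mathbf s}\frac{\Pr(t_L=\mathbf s)\Pr(t'_L=\mathbf s)}{G_x(\mathbf s)}.\tag{6.3.1}$$

*Changing the weights.* For $0\le\tau\le1$, multiply $\alpha_{ij}$, $i\in L$, by $e^{-\tau\delta_i}$. By (4.3.1) and the monotonicity of $X$, each resulting Gibbs measure $\Pr_\tau$ satisfies the hypothesis of Lemma 6.2. Its means satisfy
$$\frac{d\mu_i}{d\tau}=-\delta_iv(\mu_i)+\delta_iD_i+\sum_{i'\ne i}\delta_{i'}|\operatorname{Cov}(t_i,t_{i'})|.$$
Define $y_i(\tau)$ by $q(y_i(\tau))=e^{-\tau\delta_i}q(x_i)$. Dividing by $v(\mu_i)$, applying Lemma 6.2(1) and integrating, we get
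$$0\le\ln q(\mu_i(\tau))-\ln q(y_i(\tau))\lesssim\frac1{k\sigma}.\tag{6.3.2}$$
The left inequality implies
$$\ln\mathbf Ee^{-\langle\delta,t_L\rangle}=-\int_0^1\sum_{i\in L}\delta_i\mu_i(\tau)\,d\tau\le-\int_0^1\sum_{i\in L}\delta_iy_i(\tau)\,d\tau=\ln\sum_{\mathbf s}G_x(\mathbf s)e^{-\langle\delta,\mathbf s\rangle}.$$
Therefore $\Pr(t_L=\mathbf s)\,G_y(\mathbf s)/G_x(\mathbf s)\le\Pr_1(t_L=\mathbf s)$. Substituting the law of $t'_L$ in (6.3.1), we obtain
$$B_{F_j}(X)-B_{F_{j+1}}(X)\le\ln\frac{\Pr(\xi_1+\dots+\xi_5+S=c)}{\Pr(\xi_1+\dots+\xi_m=c)},\tag{6.3.3}$$
where $S=\sum_{i\in L}t_i$ is distributed according to $\Pr_1$ and is independent of $\xi$.

From now on, the notation of Lemma 6.2 refers to $\Pr_1$. Since $1+y_i\le2\sigma$, inequality (6.3.2) gives $y_i\le\mu_i\le2y_i$ once $K$ is large enough. It follows that $\omega\le2\sigma$ and
$$\sum_{i\in L}(\mu_i-y_i)\lesssim\frac{\omega^2}{k\sigma}\lesssim\frac\omega k.$$

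*Fourier inversion.* Put $\phi_0(z)=\prod_{i\in L}(1+y_i\zeta)^{-1}$ and $\psi(z)=\prod_{i\le5}(1+y_i\zeta)^{-1}$. The denominator in (6.3.3) is $\gtrsim1/\sigma$, so it suffices to prove that
$$\int_{-\pi}^{\pi}|\phi(z)-\phi_0(z)|\,|\psi(z)|\,d\theta\lesssim\frac1{k\sigma},\qquad z=e^{\mathrm i\theta}.\tag{6.3.4}$$

On the unit circle, $|1+x\zeta|^2=1+v(x)|\zeta|^2$ and $|\zeta|\asymp|\theta|$. Hence $|\phi_0|\lesssim\min(1,1/\lambda)$ and $|\phi_0|\le e^{-\lambda^2/(8M)}$. Each ratio $(1+y_i\zeta)/(1+\mu_i\zeta)$ has modulus at most $1$ and differs from $1$ by at most $(\mu_i-y_i)|\zeta|$. Thus $|\phi_1-\phi_0|\lesssim\lambda|\phi_0|/k$. Together with Lemma 6.2, this gives
$$|\phi-\phi_0|\lesssim\begin{cases}M^2k^{-1}\min(\lambda,\lambda^{-2})&\text{if }M\le k/4,\\ \min(1,1/\lambda)&\text{always.}\end{cases}$$

Let $\sigma_1^2=v(x_1)$. Since $x_1\ge\dots\ge x_m$, we have $\sigma\lesssim\max(\sigma_1,\omega)$ and $v(y_i)\gtrsim v_*$ for $i\le5$. Consequently
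$$|\psi|\lesssim M^{-2}\min\Big(1,\frac1{\sigma_1|\zeta|}\Big).$$

Consider the range $M\le k/4$. The function $\min(\lambda,\lambda^{-2})$ is integrable on $(0,\infty)$ against both $d\lambda$ and $d\lambda/\lambda$. So this range contributes $\lesssim k^{-1}\min(1/\omega,1/\sigma_1)\lesssim1/(k\sigma)$ to (6.3.4).

In the range $M>k/4$ we have $v_*|\zeta|^2\ge k/8$, and the integrand is $\lesssim(\sigma v_*|\theta|^3)^{-1}$. This range also contributes $\lesssim1/(k\sigma)$. ∎

## 7. Proofs of Theorems 1.1, 1.2 and 1.3

**(7.1) Proof of Theorem 1.1.**

*Concavity.* On a simplex $\{\mathbf x\ge0:\sum x_j=r\}$, the function $\eta$ is concave and upper semicontinuous, hence continuous. Let $\mathbf x$ be a row of a positive matrix in $\mathcal P$, and let $\Sigma$ be the covariance matrix of the distribution attaining $\eta(\mathbf x)$. Lemma 4.4 with $F=\emptyset$ gives $\langle y,\Sigma y\rangle\le2\sum v(x_j)y_j^2$. By Legendre duality, the second derivative of $-\eta$ in a direction $u$ with $\sum u_j=0$ is
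$$\max_y\big(2\langle u,y\rangle-\langle y,\Sigma y\rangle\big)\ge\sum_j\frac{u_j^2}{2v(x_j)}.$$
Since $g''=-1/v$, the function $X\mapsto\eta(X_{i\bullet})-g(X_{i\bullet})/2$ is concave. The same holds for columns, and $B$ is the sum of these $m+n$ functions.

*The lower bound.* Gluing the cells one at a time, Theorem 3.1 gives $B(X)\le\ln\#(R,C)$ for positive $X$. By continuity this holds on all of $\mathcal P$.

*The upper bound.* Arrange $R$ and $C$ in non-increasing order. Let $Y$ be a uniformly random table and let $X=\mathbf EY$. Then
$$x_{ij}=\sum_{s\ge1}\frac{\#(R-s\mathbf e_i,\,C-s\mathbf e_j)}{\#(R,C)}>0.$$
If two column sums vary with their total fixed, the number of tables is symmetric in them, and it is log-concave by Lemma 4.2(2). For $j<j'$, the pair $(c_j-s,c_{j'})$ is at least as balanced as $(c_j,c_{j'}-s)$, so $x_{ij}\ge x_{ij'}$. The same argument applies to rows, and hence $X$ has the monotonicity required in Theorem 3.2.

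Let $F=\{(i,j):i>5,\ j>K\}$, which may be empty. Summing the bound of Theorem 3.2 over $j$ gives
$$B_F(X)\le B(X)+O(\ln n).$$

Define a random pair in $\Omega_F$ as follows. Take the rows $i>5$ of $t$ and the columns $j>K$ of $t'$ from $Y$. Choose the remaining rows of $t$ and columns of $t'$ independently, with their maximum entropy distributions.

The parts taken from $Y$ determine $Y$ outside the corner $J=\{i\le5,\ j\le K\}$. Since $\mathbf H(Y_p)\le g(x_p)$, their entropy is at least $\ln\#(R,C)-\sum_{p\in J}g(x_p)$. Applying Lemma 6.1 to the remaining rows and columns, of which there are at most $5+K$, we get
$$H_F(X)\ge\ln\#(R,C)-\sum_{p\in J}g(x_p)+\sum_{i\le5}g(X_{i\bullet})+\sum_{j\le K}g(X_{\bullet j})-O(\ln N).$$
The three sums combine to $\sum_{p\notin F}g(x_p)$. Therefore
$$\ln\#(R,C)\le B_F(X)+O(\ln N)\le\ln\kappa+O(\ln N).\qquad∎$$

**(7.2) Proof of Theorem 1.3.** Let $a_j$ be the columns of $A$, and let $z_j$ and $v_j$ be the mean and the variance of $\xi_j$.

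*The lower bound.* We double the system repeatedly. For $r\ge0$, put
$$V_r=2^rQ+\frac I{12},\qquad \lambda_{rj}=\langle a_j,V_r^{-1}a_j\rangle,\qquad \Theta_r=\sum_{u\in\mathbb Z^d}e^{-\langle u,V_r^{-1}u\rangle/2}.$$
Let $w_{0j}$ be the probability function of $\xi_j$, and let $w_{r+1,j}$ be the convolution square of
$$x\mapsto w_{rj}(x)\,e^{-\lambda_{rj}(x-2^rz_j)^2/4}.$$
All these sequences are log-concave and summable. Put $T_r=\sum_{Ax=2^rb}\prod_jw_{rj}(x_j)$, so that $T_0=\Pr(A\xi=b)$.

Suppose that $A\sigma=2^{r+1}b$. Then $u=A(x-\sigma/2)$ is an integer vector for every integer $x$. For the weights $w_{rj}$, Lemma 4.2(1) gives
$$\begin{aligned}\Theta_rN_\sigma(0)&\ge\sum_xe^{-\langle u,V_r^{-1}u\rangle/2}\prod_jw_{rj}(x_j)w_{rj}(\sigma_j-x_j)\\&\ge\sum_x\prod_je^{-\lambda_{rj}(x_j-\sigma_j/2)^2/2}\,w_{rj}(x_j)w_{rj}(\sigma_j-x_j)\ \ge\ \prod_jw_{r+1,j}(\sigma_j).\end{aligned}$$
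The second step is Jensen's inequality for the average over the independent reflections $x_j\mapsto\sigma_j-x_j$. The third uses $2(x-\sigma/2)^2\le(x-z)^2+(\sigma-x-z)^2$, valid for all real $z$. Summing over $\sigma$ and using (4.1.1), we obtain
$$T_r^2\ge T_{r+1}/\Theta_r.\tag{7.2.1}$$

We also need a crude bound for $T_r$. Let $S_{rj}$ be a sum of $2^r$ independent copies of $\xi_j$. By total unimodularity, $2^rz$ is a convex combination of integer solutions of $Ax=2^rb$ with $\lfloor2^rz_j\rfloor\le x_j\le\lceil2^rz_j\rceil$. Hence $\ln T_r$ is at least the sum over $j$ of the piecewise linear interpolants of $\ln w_{rj}$ evaluated at $2^rz_j$. By Jensen's inequality,
$$\ln T_r\ge\sum_j\mathbf E\ln w_{rj}(S_{rj})=-\sum_j\big(\mathbf H(S_{rj})+\mathcal D_{rj}\big),$$
where $\mathcal D_{rj}$ is the relative entropy of the law of $S_{rj}$ with respect to the measure $w_{rj}$.

We have $\mathcal D_{0j}=0$, and the log-sum inequality gives $\mathcal D_{r+1,j}\le2(\mathcal D_{rj}+2^r\lambda_{rj}v_j/4)$. Also $\sum_j\lambda_{rj}v_j=\operatorname{tr}(V_r^{-1}Q)$ and $2^{-r}\mathbf H(S_{rj})\to0$. Iterating (7.2.1), we conclude that
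$$-\ln T_0\le\sum_{r\ge0}2^{-r-1}\Big(\ln\Theta_r+\frac12\operatorname{tr}\big(2^rV_r^{-1}Q\big)\Big).$$

Jensen's inequality on the unit cubes centered at integer points gives
$$\Theta_r\le\det(2\pi V_r)^{1/2}\exp\big(\operatorname{tr}V_r^{-1}/24\big).$$
So the expression in parentheses is at most $\frac12\ln\det(2\pi eV_r)$. For each eigenvalue $\nu$ of $Q$, concavity of the logarithm gives
$$\sum_{r\ge0}2^{-r-1}\ln\Big(2^r\nu+\frac1{12}\Big)=\ln2+\sum_{r\ge0}2^{-r-1}\ln\Big(\nu+\frac{2^{-r}}{12}\Big)\le\ln\Big(2\nu+\frac19\Big).$$
Thus $T_0\ge\det(2\pi e(2Q+I/9))^{-1/2}$. The lower bound follows because $4\pi e<36$.

*The upper bound.* We use a dichotomy that originates in Ball's work on sections of cubes [Bal89]; compare [BR24]. Let
$$\mathcal F=\sum_J\prod_{j\in J}\frac{v_j}3,$$
where $J$ ranges over the linearly independent sets of columns of $A$. We prove by induction on $n$ that, for every integer matrix $A$ and every $b$,
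$$\Pr(A\xi=b)\le\mathcal F^{-1/2}.\tag{7.2.2}$$
Choose $J$ at random with probability proportional to its term in $\mathcal F$, and let $p_j=\Pr(j\in J)$.

Suppose first that some $p_j>1/2$. By invertible integer row operations, make $a_j$ a multiple of the first basis vector. Delete the first row and column $j$, and let $\mathcal F'$ correspond to the remaining matrix. Then $\mathcal F=v_j\mathcal F'/(3p_j)\le v_j\mathcal F'$. Given the other variables, the first equation determines $\xi_j$, so it holds with probability at most $v_j^{-1/2}$. The induction hypothesis now gives (7.2.2).

Suppose next that all $p_j\le1/2$. Let $\phi_j$ be the characteristic function of $\xi_j$, and integrate with respect to Haar probability measures on tori. For each independent set $J$, the map $\theta\mapsto(\langle a_j,\theta\rangle)_{j\in J}$ is a surjective homomorphism of tori, so it preserves these measures. Omit the indices with $p_j=0$. Hölder's inequality with weights $\Pr(J)$ gives
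$$\Pr(A\xi=b)\le\int\prod_J\Big(\prod_{j\in J}|\phi_j(\langle a_j,\theta\rangle)|^{1/p_j}\Big)^{\Pr(J)}\le\prod_j\Big(\int|\phi_j|^{1/p_j}\Big)^{p_j}.$$
Let $k=\lfloor1/(2p_j)\rfloor\ge1/(4p_j)$. Then $\int|\phi_j|^{2k}$ is the probability that a symmetric log-concave variable of variance $2kv_j$ vanishes. By Section 4.1,
$$\int|\phi_j|^{1/p_j}\le\int|\phi_j|^{2k}\le(4kv_j)^{-1/2}\le(p_j/v_j)^{1/2}.$$
On the other hand, $\mathbf H(J)\le\sum p_j\ln(e/p_j)$, so
$$\ln\mathcal F=\mathbf H(J)+\sum_jp_j\ln\frac{v_j}3\le\sum_jp_j\ln\frac{v_j}{p_j}.$$
This proves (7.2.2).

Finally, all minors of a totally unimodular matrix are $0$ or $\pm1$, and $\binom dk3^k\le4^d$. By the Cauchy–Binet formula,
$$\det(I+Q)\le\sum_J\binom d{|J|}\prod_{j\in J}v_j\le4^d\mathcal F.\qquad∎$$

**(7.3) Proof of Theorem 1.2.** Let $W$ be positive. By Lemma 1.4 of [Ba09], $Z$ is positive and $q(z_{ij})=w_{ij}\lambda_i\mu_j$ for some positive $\lambda_i,\mu_j$. Let $\xi_{ij}$ be independent geometric variables with means $z_{ij}$. Each table $(d_{ij})$ with margins $R,C$ then has probability $\rho^{-1}\prod w_{ij}^{d_{ij}}$. Hence $T(R,C;W)/\rho$ is the probability that $\xi$ has margins $R,C$. Apply Theorem 1.3 to the incidence matrix of the complete bipartite graph, with $d=m+n$.

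For general $W$, add $\epsilon$ to every weight and let $\epsilon\downarrow0$. The objective functions decrease to an upper semicontinuous function on the compact set $\mathcal P$, and this function has a unique maximum point by strict concavity of $g$. Hence $Z$, $\rho$ and $Q$ converge, as does $T(R,C;W)$, and the inequalities pass to the limit. ∎
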